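\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[GWP for the periodic generalized Benjamin-Ono equation]{Global well-posedness for the generalized Benjamin-Ono equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the defocusing generalized Benjamin-Ono equation on the circle is globally well-posed in $H^s(\T)$, $s\geq 3/4$, for every power of the nonlinearity and for data of any size. For an arbitrary polynomial nonlinearity, the same holds for data that are small in $H^{1/2}(\T)$. Both results follow from the fact that the energy norm controls all higher Sobolev norms. We obtain the corresponding statements for every dispersion between Benjamin-Ono and KdV, and we construct global solutions that are continuous in the energy space and conserve the energy.
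\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}

We consider the initial value problem
\begin{align}\label{gbo}
\begin{cases}
\partial_tu-D^\alpha\partial_xu+\partial_xf(u)=0,\\
u(0,x)=u_0(x)\in H^s(\T),
\end{cases}
\end{align}
where $u$ is real-valued, $\T=\R/2\pi\Z$, $D^\alpha$ is the Fourier multiplier $|\xi|^\alpha$ with $\alpha\in[1,2]$, and $f$ is a real polynomial of degree $d\geq2$ with $f(0)=0$. The case $\alpha=2$ is the generalized KdV equation. Our main interest is the case $\alpha=1$, the generalized Benjamin-Ono equation
\[
\partial_tu-\mathcal H\partial_x^2u+\partial_xf(u)=0,
\]
in which $\mathcal H$ is the Hilbert transform. Setting $F(z):=\int_0^zf$, smooth solutions of \eqref{gbo} conserve the mean, the mass and the energy,
\[
\int_\T u,\qquad \int_\T u^2,\qquad E(u):=\frac12\int_\T|D^{\alpha/2}u|^2-\int_\T F(u).
\]
For defocusing nonlinearities, such as $f(u)=-u^{2j+1}$, these quantities bound the $H^{\alpha/2}$-norm for all times.

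When $\alpha=1$ and $d\geq4$, however, local well-posedness on the circle is only known in $H^s$ for $s\geq3/4$, while the energy controls $H^{1/2}$. As a result it has remained open, to our knowledge, whether smooth solutions of the defocusing equation are global. This is so already for $f(u)=-u^5$. The same gap is present for all $1\leq\alpha<4/3$. The purpose of this article is to settle this question.

\subsection{The nonlinearity as a bounded background}

In \cite{Pa}, Palacios solves the Zakharov-Kuznetsov equation around a bounded function $\Psi$ that has no decay. The term $\partial_x(\Psi u)$ loses one derivative, and no smoothing effect is available to recover it. His observation is that, at frequency $N$, this term is a perturbation on time intervals of length $1/N$, and that only the size of $\Psi$ in $L^\infty$ matters for this. The short-time method of Ionescu, Kenig and Tataru \cite{IKT} then reduces the problem to an energy estimate.

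On the circle every coefficient is a background without decay, and we apply this idea with $\Psi=f'(u)$. For $\alpha=1$ a new difficulty appears, since $H^{1/2}(\T)$ is not contained in $L^\infty(\T)$. On intervals of length $1/N$, the resonant interactions of five or more waves are exactly critical with respect to $H^{1/2}$, and each further factor of $u$ costs a power of $\log N$. For large $d$ these losses are too strong for a Gr\"onwall argument. We overcome them by splitting the background into a smooth part, which can be removed, and a rough part, which is small and therefore perturbative on longer intervals.

\subsection{Main results}

We work under one of the two usual conditions that make the energy coercive:
\begin{itemize}
\item[(A)] $F(z)\leq C(1+|z|^p)$ on $\R$ for some $p<2\alpha+2$, and $u_0$ is arbitrary;
\item[(B)] $f$ is arbitrary and $\|u_0\|_{H^{\alpha/2}}<\delta$, where $\delta=\delta(\alpha,f)>0$ is small.
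\end{itemize}
Condition (A) holds whenever $f$ has odd degree and negative leading coefficient.

\begin{thm}[Global well-posedness]\label{MT1}
Let $\alpha\in[1,2]$ and $s\geq\max\{\frac\alpha2,1-\frac\alpha4\}$. Let $u_0\in H^s(\T)$ and assume (A) or (B). Then \eqref{gbo} has a unique solution $u\in C(\R,H^s(\T))$, and
\begin{align}\label{growth}
\|u(t)\|_{H^s}\leq Ce^{C|t|}\|u_0\|_{H^s},\qquad t\in\R,
\end{align}
where $C$ depends only on $\alpha$, $f$, $s$ and $\|u_0\|_{H^{\alpha/2}}$. For every $T>0$, the map $u_0\mapsto u$ is continuous from $H^s(\T)$ into $C([-T,T],H^s(\T))$ on the set of such data.
\end{thm}

For $\alpha=1$ the range is $s\geq3/4$, which is the whole range of the known local theory. Existence holds down to the energy space.

\begin{thm}[Finite energy solutions]\label{MT2}
Let $\alpha\in[1,2]$ and $s\geq\alpha/2$. Let $u_0\in H^s(\T)$ and assume (A) or (B). Then \eqref{gbo} has a solution $u\in C(\R,H^s(\T))$ that conserves the mass and the energy and satisfies \eqref{growth}.
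\end{thm}

\begin{rem}
We do not prove uniqueness for $\frac\alpha2\leq s<1-\frac\alpha4$. In Theorem \ref{MT1}, uniqueness and continuous dependence come from the local theory of Molinet and Tanaka, recalled in Theorem \ref{MTthm}. Our contribution is the global bound.
\end{rem}

Both theorems rest on the following estimate, which needs no sign or smallness condition.

\begin{thm}[Control by the energy norm]\label{MT3}
Let $\alpha\in[1,2]$, $s\geq1/2$ and $R>0$. Let $u$ be a smooth solution of \eqref{gbo} on an interval containing $0$, on which $\|u(t)\|_{H^{\alpha/2}}\leq R$. Then \eqref{growth} holds on that interval with $C=C(\alpha,f,s,R)$. In particular, a smooth solution can only cease to exist if its $H^{\alpha/2}$-norm becomes unbounded.
\end{thm}

Let us describe the proof for $\alpha=1$. Write $u_N$ for the part of $u$ at frequency $N$. Estimates on intervals of length $1/N$ give
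\[
\|u_N\|_{L^4_tL^\infty_x}\lesssim N^{-\frac14+},\qquad \|u_N\|_{L^6_{t,x}}\lesssim N^{-\frac13+},
\]
together with a bilinear estimate. The first bound shows that $f'(u)$ belongs to $L^p_tL^\infty_x$ for every finite $p$, and that its high frequencies are small there. The second one is critical for our purposes. To improve it, we remove the background $f'(u_{\leq M})$, $M=N^{1/4}$, by a gauge transform. What is left is perturbative on intervals of length $N^{-29/30}$. These are long enough for Bourgain's periodic $L^6$ estimate to give
\begin{align}\label{gain}
\|u_N\|_{L^6_{t,x}}\lesssim N^{-\frac13-\gamma},\qquad \gamma>0.
\end{align}
In the energy estimate, we divide the symbol by the resonance function, up to a remainder that is proportional to the fifth largest frequency. The quotient is handled by an integration by parts in time. Thanks to \eqref{gain}, the remainder gains a power of the largest frequency, and this absorbs all logarithms whatever the degree of $f$.

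\subsection{Previous results}

The periodic Benjamin-Ono equation, that is, $\alpha=1$ and $f(u)=u^2$, is globally well-posed in $L^2$ by Molinet \cite{Mo}, and in $H^s$ for $s>-1/2$ by G\'erard, Kappeler and Topalov \cite{GKT}. For $f(u)=\pm u^3$, Guo, Lin and Molinet \cite{GLM} proved local well-posedness in $H^{1/2}(\T)$, and hence global well-posedness in the defocusing case. For higher powers, Molinet and Ribaud \cite{MR} obtained local well-posedness in $H^1(\T)$ by means of a gauge transform.

The work closest to ours is that of Kim and Schippa \cite{KS}. Using short-time spaces and modified energies, they proved local well-posedness for $s\geq3/4$, and local existence and a priori bounds for $s>1/2$. For the quartic nonlinearity and small data, they also obtained global existence. For general $\alpha$ and $f$, Molinet and Tanaka \cite{MT1,MT2} proved unconditional local well-posedness for $s\geq1-\alpha/4$, $s>1/2$. This reaches the energy space, and gives global results, when $\alpha\geq4/3$. The new range in Theorem \ref{MT1} is thus $1\leq\alpha<4/3$.

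On the line, local smoothing is available, and for pure powers the generalized Benjamin-Ono equation is well-posed in the energy space \cite{KeTa,Ve}. We refer to \cite{CLS} for recent scattering results in that setting.

Several of our tools are borrowed. Strichartz estimates on frequency dependent intervals go back to \cite{BGT,KoTz}, and their bilinear version is used in \cite{KS,MT2}. The gauge transform is a frequency-truncated form of those in \cite{Tao,MR}. Dividing the symbol of an energy by the resonance function is the method of correction terms of \cite{CKSTT}; see also \cite{KoTa,KS}. The use of slowly varying weights to obtain compactness is taken from \cite{KoTz}. The new points are the estimate \eqref{gain} at the energy level and its use in a single argument covering all degrees.

\subsection{Organization of this paper}

Section \ref{sec_pre} contains the notation and the short-time Strichartz estimates, and Section \ref{sec_bil} the bilinear estimate. We prove \eqref{gain} in Section \ref{sec_gauge} and the energy estimate in Section \ref{sec_energy}. The three theorems are deduced in Section \ref{sec_gwp}.

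\section{Preliminaries}\label{sec_pre}

\subsection{Basic notations}

We write $\varphi=\sum_{\xi\in\Z}\hat\varphi(\xi)e^{i\xi x}$ and set $\omega(\xi):=\xi|\xi|^\alpha$. The linear group $S(t)$ is the multiplier $e^{it\omega(\xi)}$, and $\mathcal L:=\partial_t-D^\alpha\partial_x$. We let $P_J$ denote the sharp Fourier projection on an interval $J\subset\R$. By the theorem of M.~Riesz, these projections are uniformly bounded on $L^6(\T)$.

A \emph{block of size $N$}, where $N\in\{1,2,4,\dots\}$, is one of the intervals $[N,2N)$ and $(-2N,-N]$. The size of a block $I$ is denoted by $N_I$, and we put $u_I:=P_Iu$. A function with zero mean is the sum of its blocks.

In Sections \ref{sec_pre} to \ref{sec_energy}, $u$ is a smooth solution of \eqref{gbo} such that
\begin{align}\label{hyp}
u\text{ is defined on }[0,T],\quad T\leq1,\qquad \int_\T u=0,\qquad \sup_{[0,T]}\|u(t)\|_{H^{\alpha/2}}\leq R.
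\end{align}
Space-time norms are taken over $[0,T]\times\T$ unless we say otherwise, and $\eps>0$ is arbitrarily small. Implicit constants may depend on $\alpha$, $d$, $R$, $\eps$, on a bound for the coefficients of $f$, and on the constants in \eqref{weight} below. They do not depend on $T$ or on higher norms of $u$.

By Bernstein's inequality,
\begin{align}\label{bern}
\|u_I\|_{L^\infty_{t,x}}\lesssim1\qquad\text{for every block }I.
\end{align}
We measure the size of the background by
\[
B(t):=1+\sum_I\|u_I(t)\|_{L^\infty}.
\]

\subsection{Function spaces}

A smooth function $a:(0,\infty)\to(0,\infty)$ is called a \emph{weight} if
\begin{align}\label{weight}
a(\xi)/\xi\ \text{ is nondecreasing},\qquad |a^{(j)}(\xi)|\leq C_j\xi^{-j}a(\xi)\quad\text{for all }j\geq1.
\end{align}
Then $a(2\xi)\lesssim a(\xi)$. The main example is $a(\xi)=\xi^{2s}$ with $s\geq1/2$. We set
\[
\|\varphi\|_a^2:=\sum_{\xi\neq0}a(|\xi|)|\hat\varphi(\xi)|^2,\qquad A:=\sup_{[0,T]}\|u(t)\|_a.
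\]
The short-time structure is encoded in the norm
\[
\|v\|_{Y_N}:=\|v\|_{L^\infty_tL^2_x}+N^{-1}\|\mathcal Lv\|_{L^\infty_tL^2_x}.
\]
It is invariant under translations in $x$, it does not increase under the projections $P_J$, and it is nonincreasing in $N$.

\subsection{Linear estimates}

If $J\subset[0,T]$ is an interval with left endpoint $t_0$ and $|J|\leq1/N$, then for $t\in J$
\begin{align}\label{duh}
\begin{gathered}
v(t)=S(t-t_0)v(t_0)+\int_J\mathbf 1_{\{t'<t\}}S(t-t')\mathcal Lv(t')\,dt',\\
\|v(t_0)\|_{L^2}+\int_J\|\mathcal Lv(t')\|_{L^2}\,dt'\leq\|v\|_{Y_N}.
\end{gathered}
\end{align}
By Minkowski's inequality, Lebesgue norm estimates for free waves on $J$, or for their products, therefore extend to functions in $Y_N$. The next lemma places the blocks of $u$ in these spaces.

\begin{lem}\label{lem_Y}
Let $a$ be a weight and let $I$ be a block of size $N$. Then
\begin{align}
\|f(u(t))\|_a&\lesssim B(t)^{d-1}\|u(t)\|_a,\label{moser}\\
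\|u_I\|_{Y_N}&\lesssim N^{\eps}a(N)^{-1/2}A,\label{Ya}\\
\|u_I\|_{Y_N}&\lesssim N^{-\alpha/2+\eps}.\label{Ye}
\end{align}
\end{lem}

\begin{proof}
Expand each power $u^k$, $k\leq d$, into blocks. A product of blocks contributes to $P_I(u^k)$ only if the largest one has size at least $N/(2d)$. We estimate that block in $L^2$ and the others in $L^\infty$. By \eqref{bern},
\[
\|P_If(u)\|_{L^2}\lesssim\sum_{N_{I'}\geq N/(2d)}\|u_{I'}\|_{L^2}\min\{B(t),1+\log N_{I'}\}^{d-1}.
\]
In this sum $a(N)\lesssim(N/N_{I'})a(N_{I'})$, by \eqref{weight}. Choosing $B(t)$ in the minimum and applying Schur's test, we get \eqref{moser}. Choosing the logarithm, we get $\|P_If(u)\|_{L^2}\lesssim N^\eps a(N)^{-1/2}A$. This proves \eqref{Ya}, because $\mathcal Lu_I=-\partial_xP_If(u)$. Finally, \eqref{Ye} is the case $a(\xi)=\xi^\alpha$.
\end{proof}

\subsection{Strichartz estimates}

\begin{lem}\label{lem_str}
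If $v(t)$ has its spectrum in a block $I$ of size $N$, then
\[
\|v\|_{L^4_tL^\infty_x}\lesssim N^{1/4}\|v\|_{Y_N},\qquad \|v\|_{L^6_{t,x}}\lesssim N^{1/6}\|v\|_{Y_N}.
\]
\end{lem}

\begin{proof}
Let $0<|t|\leq N^{-\alpha}$ and $\lambda:=|t|N^{\alpha-1}\leq1/N$. On $I$ we have $|t\omega''|\sim\lambda$, so van der Corput's second derivative test gives
\[
\Big|\sum_{\xi\in I\cap\Z}e^{i(x\xi+t\omega(\xi))}\Big|\lesssim N\lambda^{1/2}+\lambda^{-1/2}\lesssim N^{(1-\alpha)/2}|t|^{-1/2}.
\]
By the $TT^*$ argument and the Hardy-Littlewood-Sobolev inequality, the $L^4_tL^\infty_x$-norm of $S(t)P_I\varphi$ on an interval of length $N^{-\alpha}$ is $\lesssim N^{(1-\alpha)/4}\|\varphi\|_{L^2}$. On an interval of length $1/N$ it is therefore $\lesssim\|\varphi\|_{L^2}$. We apply \eqref{duh} and sum the fourth powers over at most $N$ such intervals, which proves the first bound. The second one follows from $\|v\|_{L^6_{t,x}}^6\leq\|v\|_{L^4_tL^\infty_x}^4\|v\|_{L^\infty_tL^2_x}^2$.
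\end{proof}

\begin{cor}\label{cor_B}
For $4\leq p<\infty$ and every block $I$,
\[
\|u_I\|_{L^p_tL^\infty_x}\lesssim_pN_I^{-1/(p+1)},\qquad \|B\|_{L^p([0,T])}\lesssim_p1.
\]
\end{cor}

\begin{proof}
Lemma \ref{lem_str} and \eqref{Ye} give $\|u_I\|_{L^4_tL^\infty_x}\lesssim N_I^{-1/4+\eps}$. We interpolate with \eqref{bern} and then sum over the blocks.
\end{proof}

\section{Short time bilinear estimates}\label{sec_bil}

Two intervals $E_1,E_2\subset\R$ are said to be \emph{separated at scale $N$} if
\[
\big||\xi_1|-|\xi_2|\big|\geq N/24\qquad\text{for all }\xi_1\in E_1,\ \xi_2\in E_2.
\]

\begin{lem}\label{lem_bil}
Let $N\geq1$. If $v_1(t)$ and $v_2(t)$ have their spectra in intervals $E_1$ and $E_2$ that are separated at scale $N$, then
\[
\|v_1v_2\|_{L^2_{t,x}}\lesssim\|v_1\|_{Y_N}\|v_2\|_{Y_N}.
\]
\end{lem}

\begin{proof}
Fix $\zeta\in\Z$ and put $\lambda(\xi):=\omega(\xi)+\omega(\zeta-\xi)$. On the interval $E_1\cap(\zeta-E_2)$,
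\[
|\lambda'(\xi)|=(\alpha+1)\big||\xi|^\alpha-|\zeta-\xi|^\alpha\big|\gtrsim N.
\]
So $\lambda$ is monotone there, and its values at the integers are at mutual distance $\gtrsim N$. Hence $\int_J|\sum_\xi c_\xi e^{it\lambda(\xi)}|^2dt\lesssim N^{-1}\sum_\xi|c_\xi|^2$ whenever $|J|\leq1/N$. We take $c_\xi=\hat\varphi_1(\xi)\hat\varphi_2(\zeta-\xi)$, where $\varphi_j$ has its spectrum in $E_j$, and sum over $\zeta$. This yields
\[
\|S(t)\varphi_1\,S(t)\varphi_2\|_{L^2(J\times\T)}^2\lesssim N^{-1}\|\varphi_1\|_{L^2}^2\|\varphi_2\|_{L^2}^2.
\]
It remains to apply \eqref{duh} to both factors and to sum over $O(N)$ intervals.
\end{proof}

\section{Strichartz estimates on the background of the low frequencies}\label{sec_gauge}

The aim of this section is the following improvement of Lemma \ref{lem_str}.

\begin{prop}\label{prop_L6}
There is $\gamma=\gamma(\alpha)\in(0,\frac1{200}]$ such that, under \eqref{hyp}, every block $I$ satisfies
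\[
\|u_I\|_{L^6_{t,x}}\lesssim N_I^{-\frac13-\gamma}.
\]
\end{prop}

For $\alpha>1$ this follows at once from Lemma \ref{lem_str} and \eqref{Ye}, with $\gamma=\min\{\frac{\alpha-1}4,\frac1{200}\}$. In the rest of the section we take $\alpha=1$. Since $u$ is real, we may suppose that $I=[N,2N)$, and by \eqref{bern} we may suppose that $N$ is large. We shall use Bourgain's estimate \cite{Bo}: for $K\geq1$,
\begin{align}\label{bourgain}
\Big\|\sum_{|\xi|\leq K}c_\xi e^{i(x\xi+t\xi^2)}\Big\|_{L^6(\T^2)}\lesssim K^\eps\Big(\sum_\xi|c_\xi|^2\Big)^{1/2}.
\end{align}

Fix $\chi\in C_c^\infty((\frac12,4))$ equal to $1$ on $[1,2]$, and let $\Pi$ be the multiplier $\chi(\xi/N)$. We set $M:=N^{1/4}$ and
\[
v:=\Pi u,\qquad u_\ell:=\sum_{N_{I'}\leq M}u_{I'},\qquad u_h:=u-u_\ell,\qquad V:=f'(u_\ell).
\]
The function $V$ is real-valued, and $\|v\|_{L^\infty_tL^2_x}\lesssim N^{-1/2}$. We first write the equation for $v$ on the background of $V$.

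\begin{lem}\label{lem_para}
We have $\|V\|_{L^\infty_{t,x}}\lesssim N^\eps$ and $\|V_x\|_{L^\infty_{t,x}}+\|V_t\|_{L^\infty_{t,x}}\lesssim M^3$. Moreover,
\[
v_t+iv_{xx}+Vv_x=G,\qquad\text{with}\qquad \|G\|_{L^6_tL^2_x}\lesssim N^{\frac12-\frac1{30}}.
\]
\end{lem}

\begin{proof}
By \eqref{bern}, $\|u_\ell\|_{L^\infty}\lesssim\log M$ and $\|\partial_xu_\ell\|_{L^\infty}\lesssim M$. Since $H^{1/2}(\T)\subset L^q(\T)$ for all finite $q$, we have $\|f(u)\|_{L^2}\lesssim1$. The equation and Bernstein's inequality then give $\|\partial_tu_\ell\|_{L^\infty}\lesssim M^{5/2}$. The bounds on $V$ follow.

On positive frequencies $\mathcal L=\partial_t+i\partial_x^2$, and so $v_t+iv_{xx}=-\partial_x\Pi f(u)$. By Taylor's formula,
\[
f(u)=f(u_\ell)-Vu_\ell+Vu+Z,\qquad Z:=\sum_{j=2}^d\frac1{j!}f^{(j)}(u_\ell)u_h^j.
\]
The first two terms have frequencies $O(M)$ and are annihilated by $\Pi$. Hence
\[
G=-V_xv-\partial_x[\Pi,V]u-\partial_x\Pi Z.
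\]
Only frequencies of $u$ comparable to $N$ enter the commutator, and its output has frequencies $O(N)$. Writing $\Pi$ as a convolution, we see that $[\Pi,V]$ has norm $\lesssim N^{-1}\|V_x\|_{L^\infty}$ on $L^2$. The first two terms of $G$ are therefore $O(M^3N^{-1/2})=O(N^{1/4})$ in $L^2$.

Now expand $Z$ into products of blocks. In a product that contributes to $\Pi Z$, the largest block has size $K\gtrsim N$, and at least one other block has size greater than $M$. We estimate the first in $L^2$, the second in $L^\infty$, and the remaining ones by \eqref{bern}. Summing over $K$,
\[
\|\Pi Z(t)\|_{L^2}\lesssim N^{-\frac12+\eps}\,b(t),\qquad b(t):=\sum_{N_{I'}>M}\|u_{I'}(t)\|_{L^\infty}.
\]
By Corollary \ref{cor_B}, $\|b\|_{L^6}\lesssim M^{-1/7}=N^{-1/28}$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_L6} for $\alpha=1$]
Let $\mu(t)$ be the mean of $V(t)$, and let $\Phi(t)$ be the primitive of $\frac12(V(t)-\mu(t))$ with zero mean. It is real and periodic. For $w:=e^{-i\Phi}v$, a direct computation gives
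\[
w_t+iw_{xx}+\mu w_x=e^{-i\Phi}G-\big(i\Phi_t-\Phi_{xx}-i\Phi_x^2+iV\Phi_x\big)w=:G_1.
\]
By Lemma \ref{lem_para}, the coefficient of $w$ on the right is $O(M^3)$ in $L^\infty$. Thus $\|G_1\|_{L^6_tL^2_x}\lesssim N^{\frac12-\frac1{30}}$. The change of variables $x\mapsto x+\int_0^t\mu$ removes the term $\mu w_x$. It commutes with Fourier multipliers and preserves the norms below.

Let $P:=P_{[-8N,8N]}$ and $\tau:=N^{-29/30}$. On an interval $J\subset[0,T]$ of length at most $\tau$, Duhamel's formula and \eqref{bourgain} give
\[
\|Pw\|_{L^6(J\times\T)}\lesssim N^\eps\big(N^{-1/2}+\tau^{5/6}\|G_1\|_{L^6(J,L^2)}\big).
\]
We sum the sixth powers over $O(1/\tau)$ intervals and obtain
\[
\|Pw\|_{L^6_{t,x}}^6\lesssim N^{6\eps}\big(\tau^{-1}N^{-3}+\tau^5N^{3-\frac15}\big)\lesssim N^{-2-\frac1{30}+6\eps}.
\]

To treat $(1-P)w$, we apply a smooth frequency cutoff to write $e^{-i\Phi}=g+h$. Here $g$ has its spectrum in $[-2N,2N]$ and $\|h\|_{L^\infty}\lesssim N^{-1}\|\Phi_x\|_{L^\infty}\lesssim N^{-1+\eps}$. Then $(1-P)w=(1-P)(hv)$. Its $L^6_{t,x}$-norm is $O(N^{-1+\eps})$, because $\|v(t)\|_{L^6}\lesssim1$.

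Since $|v|=|w|$ and $u_I=P_Iv$, we conclude that $\|u_I\|_{L^6_{t,x}}\lesssim N^{-\frac13-\frac1{180}+\eps}$. Hence we may take $\gamma=1/200$.
\end{proof}

\section{Energy estimates}\label{sec_energy}

In this section we prove the following a priori bound.

\begin{prop}\label{prop_energy}
Let $a$ be a weight. There is $T_0>0$, depending only on the quantities listed after \eqref{hyp}, such that \eqref{hyp} and $T\leq T_0$ imply
\[
\sup_{[0,T]}\|u(t)\|_a^2\leq2\|u(0)\|_a^2.
\]
\end{prop}

The proof requires a decomposition of the symbol and an estimate for its resonant part. We give these first.

\subsection{Decomposition of the symbol}

Let $3\leq n\leq d+1$ and $m(\xi):=\xi a(|\xi|)$. For $\xi\in\R^n$ we put
\[
\Theta(\xi):=\sum_{j=1}^nm(\xi_j),\qquad \Omega(\xi):=\sum_{j=1}^n\omega(\xi_j).
\]
To a symbol $\sigma$ we associate the form
\[
\Lambda(\sigma;v_1,\dots,v_n):=\sum_{\xi_1+\dots+\xi_n=0}\sigma(\xi)\prod_{j=1}^n\hat v_j(\xi_j).
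\]
A \emph{box} is a product $\mathbf I=I_1\times\dots\times I_n$ of blocks with sizes $N_1\geq\dots\geq N_n$ that meets the hyperplane $\Gamma:=\{\xi_1+\dots+\xi_n=0\}$. For a box, $N_2\geq N_1/(2n)$. There are $O((1+\log N_1)^n)$ boxes with a given $N_1$.

Let $\mathbf I^*$ be the set of $\xi\in\R^n$ such that, for every $j$, $\xi_j$ has the sign of $I_j$ and $N_j/2\leq|\xi_j|\leq4N_j$. We define
\[
\|\sigma\|_{\mathbf I}:=\sum_{|\beta|\leq n+1}\sup_{\mathbf I^*}N_1^{\beta_1}\cdots N_n^{\beta_n}|\partial^\beta\sigma|.
\]
We have $\|\sigma\sigma'\|_{\mathbf I}\lesssim\|\sigma\|_{\mathbf I}\|\sig'\|_{\mathbf I}$. Also, if $\|\sigma\|_{\mathbf I}\lesssim\rho$ and $|\sigma|\gtrsim\rho$ on $\mathbf I^*$, then $\|1/\sigma\|_{\mathbf I}\lesssim1/\rho$. Multiplying $\sigma$ by a cutoff adapted to $\mathbf I\subset\mathbf I^*$ and using Fourier inversion, we find a kernel $k$ such that
\begin{align}\label{sep}
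\Lambda(\sigma;v_1,\dots,v_n)=\int_{\R^n}k(y)\int_\T\prod_{j=1}^nv_j(x+y_j)\,dx\,dy,\qquad \|k\|_{L^1}\lesssim\|\sigma\|_{\mathbf I},
\end{align}
whenever each $v_j$ has its spectrum in $I_j$. From now on $c:=1/(16n)$.

\begin{lem}\label{lem_div}
For every box $\mathbf I$ there are symbols $\sigma_1,\sigma_2$ such that
\[
\Theta=\sigma_1\Omega+\sigma_2\quad\text{on }\mathbf I\cap\Gamma,\qquad \|\sigma_1\|_{\mathbf I}\lesssim a(N_1)/N_1.
\]
If $n\leq4$, then $\sigma_2=0$. If $n\geq5$, then
\begin{align}
\|\sigma_2\|_{\mathbf I}&\lesssim a(N_1)N_5,\label{s2a}\\
\|\sigma_2\|_{\mathbf I}&\lesssim a(N_1)(N_3N_4)^{1/2}(N_3/N_1)^{1/2}\qquad\text{whenever }N_3\leq cN_1.\label{s2b}
\end{align}
\end{lem}

\begin{proof}
If $n\geq5$ and $N_5>cN_1$, we take $\sigma_1=0$ and $\sigma_2=\Theta$. Assume from now on that $n\leq4$ or $N_5\leq cN_1$.

Let $g$ stand for $m$ or $\omega$. In both cases $g$ is odd and $g(\xi)=\xi a_g(|\xi|)$ for a weight $a_g$, namely $a_m=a$ and $a_\omega(\xi)=\xi^\alpha$.

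\smallskip
\textbf{Step 1: reduction to four frequencies.} Let $e:=\sum_{j\geq5}\xi_j$, so that $|e|\leq N_1/4$ on $\mathbf I^*$. Put $\tilde\xi_1:=\xi_1+e$ and $\tilde\xi_j:=\xi_j$ for $j=2,3,4$, where $\xi_4:=0$ if $n=3$. Then $\tilde\xi_1$ has the sign of $\xi_1$ and size $\sim N_1$, and $\tilde\xi_1+\dots+\tilde\xi_4=0$ on $\Gamma$. We have
\[
\sum_{j=1}^ng(\xi_j)=\sum_{j=1}^4g(\tilde\xi_j)+E_g,\qquad E_g:=\sum_{j\geq5}g(\xi_j)-e\int_0^1g'(\xi_1+\theta e)\,d\theta.
\]
Here $E_g=0$ if $n\leq4$, and $\|E_g\|_{\mathbf I}\lesssim a_g(N_1)N_5$ otherwise.

We record one more bound. Let $\ell>0$ be a linear combination of $|\tilde\xi_1|,\dots,|\tilde\xi_4|$ with coefficients in $[0,1]$. Then $N_j|\partial_j\ell|\lesssim\ell\lesssim N_1$ on $\mathbf I^*$ for every $j$. By \eqref{weight}, uniformly in the coefficients,
\begin{align}\label{gpp}
\|g''(\ell)\|_{\mathbf I}\lesssim a_g(N_1)/N_1.
\end{align}

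\smallskip
\textbf{Step 2: division.} Since the $\tilde\xi_j$ add up to zero, there are two possible sign patterns. Integrals in $\theta$ are taken over $[0,1]^2$.

Suppose first that three of the $\tilde\xi_j$ have the same sign. We include here the case $n=3$, in which one of the three is zero. Denote their absolute values by $r_1,r_2,r_3$, ordered by dyadic size. Then $r_1\sim N_1$, and $r_3\lesssim r_2\sim K$ for some $K\in\{N_1,\dots,N_n\}$. On $\Gamma$, and up to a sign that does not depend on $g$, the sum $\sum_jg(\tilde\xi_j)$ equals
\begin{align*}
q_g&:=g(r_1+r_2+r_3)-g(r_1)-g(r_2)-g(r_3)\\
&\phantom{:}=r_1r_2\int g''(\theta_1r_1+\theta_2r_2)\,d\theta+(r_1+r_2)r_3\int g''\big(\theta_1(r_1+r_2)+\theta_2r_3\big)\,d\theta.
\end{align*}
By \eqref{gpp}, $\|q_g\|_{\mathbf I}\lesssim a_g(N_1)K$. Since $\omega''(\xi)=\alpha(\alpha+1)\xi^{\alpha-1}$ for $\xi>0$, we also have $q_\omega\gtrsim N_1^\alpha K$ on $\mathbf I^*$.

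Suppose next that the $\tilde\xi_j$ are, in some order, $r_1,r_2,-r_3,-r_4$ with all $r_j>0$. On $\Gamma$ we have $r_1+r_2=r_3+r_4$, and then
\[
\sum_jg(\tilde\xi_j)=(r_3-r_2)(r_4-r_2)\,q_g,\qquad q_g:=\int g''(\ell_\theta)\,d\theta,
\]
where
\[
\ell_\theta:=\theta_1\theta_2r_1+(1-\theta_1)(1-\theta_2)r_2+\theta_1(1-\theta_2)r_3+(1-\theta_1)\theta_2r_4.
\]
Indeed, $\ell_\theta=r_2+\theta_1(r_3-r_2)+\theta_2(r_4-r_2)$ on $\Gamma$. By \eqref{gpp}, $\|q_g\|_{\mathbf I}\lesssim a_g(N_1)/N_1$. Moreover, $q_\omega\gtrsim N_1^{\alpha-1}$ on $\mathbf I^*$, because $\ell_\theta\gtrsim N_1$ for $\theta\in[\frac14,\frac34]^2$.

In both cases we set $\sigma_1:=q_m/q_\omega$ and $\sigma_2:=E_m-\sigma_1E_\omega$. Then $\Theta=\sigma_1\Omega+\sigma_2$ on $\mathbf I\cap\Gamma$, and $\|\sigma_1\|_{\mathbf I}\lesssim a(N_1)N_1^{-\alpha}$. We have $\sigma_2=0$ for $n\leq4$, and \eqref{s2a} holds for $n\geq5$.

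\smallskip
\textbf{Step 3: two dominant frequencies.} Let $n\geq5$ and $N_3\leq cN_1$. Then $\xi_1$ and $\xi_2$ have opposite signs and $N_2\geq N_1/2$. Thus
\[
g(\xi_1)+g(\xi_2)=(\xi_1+\xi_2)\,q'_g,\qquad q'_g:=\int_0^1g'\big(\theta|\xi_1|+(1-\theta)|\xi_2|\big)\,d\theta.
\]
This gives a second decomposition of $\Theta$, with
\[
\sigma_1':=q_m'/q_\omega',\qquad \sigma_2':=\sum_{j\geq3}\big(m(\xi_j)-\sigma_1'\omega(\xi_j)\big).
\]
As before, $\|\sigma_1'\|_{\mathbf I}\lesssim a(N_1)N_1^{-\alpha}$. Since $a(\xi)/\xi$ is nondecreasing and $\alpha\geq1$,
\[
\|\sigma_2'\|_{\mathbf I}\lesssim N_3a(N_3)+a(N_1)N_1^{-\alpha}N_3^{\alpha+1}\lesssim a(N_1)N_3^2/N_1.
\]
We keep the first decomposition if $N_5\leq N_3^2/N_1$, and the second one otherwise. The resulting remainder has norm $\lesssim a(N_1)\min\{N_5,N_3^2/N_1\}$. This gives \eqref{s2a}. It also gives \eqref{s2b}, upon bounding the minimum by the geometric mean and using $N_5\leq N_4$.
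\end{proof}

\subsection{The resonant contribution}

Given a box, we abbreviate $u_j:=u_{I_j}$.

\begin{lem}\label{lem_res}
Let $n\geq5$, let $\mathbf I$ be a box with $N_1^{-\gamma}\leq c$, and let $\sigma_2$ be given by Lemma \ref{lem_div}. Then, for $t\in[0,T]$,
\[
\Big|\int_0^t\Lambda(\sigma_2;u_1,\dots,u_n)\,dt'\Big|\lesssim N_1^{-\gamma/3}A^2.
\]
\end{lem}

\begin{proof}
Write $N:=N_1$ and take $\eps=\gamma/100$. All the estimates we use are invariant under a fixed translation of each factor. By \eqref{sep}, it therefore suffices to bound $\|\sigma_2\|_{\mathbf I}\,\mathcal J$, where
\[
\mathcal J:=\Big|\int_0^t\int_\T u_1\cdots u_n\Big|
\]
and the translations are omitted from the notation. For $u_1$ and $u_2$ we use \eqref{Ya} and Lemma \ref{lem_str}. For the other factors we use \eqref{Ye} and Proposition \ref{prop_L6}. Factors that do not appear below are estimated by \eqref{bern}.

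\smallskip
\textbf{Case 1: $N_3\leq N^{1-\gamma}$.} Then $N_3\leq cN$ and $N_2\geq N/2$. The pairs $(I_1,I_3)$ and $(I_2,I_4)$ are separated at scale $N$, so Lemma \ref{lem_bil} gives
\[
\mathcal J\lesssim\|u_1u_3\|_{L^2_{t,x}}\|u_2u_4\|_{L^2_{t,x}}\lesssim N^{4\eps}a(N)^{-1}(N_3N_4)^{-1/2}A^2.
\]
By \eqref{s2b}, $\|\sigma_2\|_{\mathbf I}\,\mathcal J\lesssim N^{4\eps-\gamma/2}A^2$.

\smallskip
\textbf{Case 2: $N_3>N^{1-\gamma}$ and $N_5\leq cN$.} The pair $(I_1,I_5)$ is separated at scale $N$. Hence
\[
\mathcal J\lesssim\|u_1u_5\|_{L^2_{t,x}}\prod_{j=2}^4\|u_j\|_{L^6_{t,x}}\lesssim N^{\frac16+3\eps}a(N)^{-1}N_5^{-\frac12}(N_3N_4)^{-\frac13-\gamma}A^2.
\]
We use \eqref{s2a} and the inequality $N_5^{1/2}N_4^{-1/3-\gamma}\leq N_3^{1/6-\gamma}$ to get
\[
\|\sigma_2\|_{\mathbf I}\,\mathcal J\lesssim N^{\frac16+3\eps}N_3^{-\frac16-2\gamma}A^2\lesssim N^{-\gamma}A^2.
\]

\smallskip
\textbf{Case 3: $N_5>cN$.} Now $N_1\sim\dots\sim N_5$ and $\|\sigma_2\|_{\mathbf I}\lesssim a(N)N$. We split each of $I_1,\dots,I_5$ into at most $24$ intervals of length at most $N/24$. It is enough to treat one choice $E_1,\dots,E_5$ of these intervals. The projections $P_{E_j}u_j$ obey the same bounds in $Y_N$ and $L^6_{t,x}$ as the $u_j$.

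Suppose that two of the $E_j$ are separated at scale $N$. We apply Lemma \ref{lem_bil} to that pair and estimate the other three factors in $L^6_{t,x}$. At least one of the three has index $j\geq3$, and for it Proposition \ref{prop_L6} gains a factor $N^{-\gamma}$. Therefore
\[
\mathcal J\lesssim a(N)^{-1}A^2\,N^{-\frac32+5\eps}\,N^{\frac12}\,N^{-\gamma},
\]
and $\|\sigma_2\|_{\mathbf I}\,\mathcal J\lesssim N^{5\eps-\gamma}A^2$.

Suppose that no two of the $E_j$ are separated at scale $N$. If $\xi_j\in E_j$ for $j\leq5$, then $||\xi_j|-|\xi_1||\leq N/8$. A sum of five signs is odd, so
\[
|\xi_1+\dots+\xi_5|\geq|\xi_1|-4\cdot N/8\geq N/2.
\]
Thus the integral vanishes unless $n\geq6$ and $N_6\gtrsim N$. In that case we estimate six factors in $L^6_{t,x}$ and find
\[
\mathcal J\lesssim a(N)^{-1}A^2\,N^{\frac13+2\eps}\,N^{-\frac43-4\gamma}.
\]
Hence $\|\sigma_2\|_{\mathbf I}\,\mathcal J\lesssim N^{2\eps-4\gamma}A^2$, which completes the proof.
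\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_energy}]
Write $f(z)=\sum_{k=1}^df_kz^k$. From the equation, after symmetrizing the frequencies,
\[
\frac d{dt}\|u\|_a^2=\sum_{n=3}^{d+1}\frac{2if_{n-1}}n\,\Lambda(\Theta;u,\dots,u).
\]
The linear part of $f$ does not contribute, since $m$ is odd. We decompose each factor into blocks and use the symmetry of $\Theta$ to order them. This gives
\begin{align}\label{start}
\|u(t)\|_a^2-\|u(0)\|_a^2\lesssim\sum_{n=3}^{d+1}\sum_{\mathbf I}\Big|\int_0^t\Lambda(\Theta;u_1,\dots,u_n)\,dt'\Big|.
\end{align}
Let $N_0$ be a large number, with $N_0^{-\gamma}\leq1/(16(d+1))$.

\smallskip
\textbf{Step 1: low frequencies.} We have $\|\Theta\|_{\mathbf I}\lesssim N_1a(N_1)$. By \eqref{sep} and \eqref{bern}, each integrand in \eqref{start} is $O(N_1A^2)$. The boxes with $N_1\leq N_0$ therefore contribute $O(TN_0^2A^2)$.

\smallskip
\textbf{Step 2: integration by parts in time.} For $N_1>N_0$ we apply Lemma \ref{lem_div}. Since $\partial_t\hat u=i\omega\hat u-i\xi\widehat{f(u)}$,
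\[
i\Lambda(\Theta;u_1,\dots,u_n)=\frac d{dt}\Lambda(\sigma_1;u_1,\dots,u_n)+\sum_{j=1}^n\mathcal R_{\mathbf I}^j+i\Lambda(\sigma_2;u_1,\dots,u_n).
\]
Here $\mathcal R_{\mathbf I}^j$ is obtained from $\Lambda(\sigma_1;u_1,\dots,u_n)$ by replacing $u_j$ with $\partial_xP_{I_j}f(u)$.

By \eqref{sep} and \eqref{bern}, $|\Lambda(\sigma_1;u_1,\dots,u_n)|\lesssim N_1^{-1}A^2$ at every time. Together with Lemma \ref{lem_res} and the bound on the number of boxes, this shows that the boundary terms and the terms with $\sigma_2$ contribute $O(N_0^{-\gamma/4}A^2)$ to \eqref{start}.

\smallskip
\textbf{Step 3: the terms $\mathcal R_{\mathbf I}^j$.} These are estimated at a fixed time. For $j=1$, the factor $1/N_1$ in $\sigma_1$ cancels the derivative, so that
\[
|\mathcal R_{\mathbf I}^1|\lesssim a(N_1)\|P_{I_1}f(u)\|_{L^2}\|u_2\|_{L^2}\prod_{l\geq3}\|u_l\|_{L^\infty}.
\]
The sum over $I_3,\dots,I_n$ produces $B(t)^{n-2}$. We sum over $I_1$ and $I_2$, which have comparable sizes, by the Cauchy-Schwarz inequality and \eqref{moser}. The result is $O(B(t)^{2d}A^2)$. The case $j=2$ is identical.

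For $j\geq3$, Bernstein's inequality and \eqref{moser} with $a(\xi)=\xi$ give
\[
\sum_{I_j:\,N_j\leq N_1}\|\partial_xP_{I_j}f(u)\|_{L^\infty}\lesssim N_1B(t)^{d-1}.
\]
We estimate $u_1$ and $u_2$ in $L^2$ and the remaining factors in $L^\infty$, and again obtain $O(B(t)^{2d}A^2)$ after summation. By Corollary \ref{cor_B}, $\int_0^TB^{2d}\lesssim T^{1/2}$.

\smallskip
Collecting the three steps, we arrive at
\[
A^2\leq\|u(0)\|_a^2+C\big(N_0^{-\gamma/4}+TN_0^2+T^{1/2}\big)A^2.
\]
The quantity $A$ is finite because $u$ is smooth. We choose first $N_0$ and then $T_0$ so that the coefficient of $A^2$ on the right is at most $1/2$.
\end{proof}

\section{Global well-posedness}\label{sec_gwp}

We use two known local results. The first is classical and follows from the energy method (see \cite{ABFS}). Every smooth $u_0$ generates a unique maximal smooth solution of \eqref{gbo}, and its $H^2$-norm is unbounded near any finite endpoint of the interval of existence. The second is the following.

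\begin{thm}[\cite{MT1,MT2}]\label{MTthm}
Let $\alpha\in[1,2]$, $s\geq1-\alpha/4$ and $s>1/2$. For every $\rho>0$ there is $T>0$ such that each $u_0$ with $\|u_0\|_{H^s}\leq\rho$ generates a solution of \eqref{gbo} in $C([-T,T],H^s(\T))$. The solution is unique in this class and depends continuously on $u_0$.
\end{thm}

\subsection{A priori estimates for smooth solutions}

\begin{proof}[Proof of Theorem \ref{MT3}]
Let $\bar u$ be the mean of $u$, which is constant in time and bounded in terms of $R$. Then $u-\bar u$ solves \eqref{gbo} with the nonlinearity $f(\bar u+\cdot)-f(\bar u)$, whose coefficients are bounded in terms of $f$ and $R$. We apply Proposition \ref{prop_energy} on consecutive intervals of length $T_0$, and use the symmetry $(t,x)\mapsto(-t,-x)$ for negative times. For every weight $a$, this gives
\begin{align}\label{weighted}
\|u(t)\|_a^2\leq2^{1+|t|/T_0}\|u(0)\|_a^2.
\end{align}
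The choice $a(\xi)=\xi^{2s}$ yields \eqref{growth}. The last assertion of the theorem follows by taking $s=2$.
\end{proof}

\begin{lem}\label{lem_coer}
Let $u_0$ be smooth and assume (A) or (B). Then the smooth solution is global, and $\sup_t\|u(t)\|_{H^{\alpha/2}}$ is bounded in terms of $\alpha$, $f$ and $\|u_0\|_{H^{\alpha/2}}$.
\end{lem}

\begin{proof}
Let $X(t):=\|u(t)\|_{H^{\alpha/2}}^2$. The energy is continuous and bounded on bounded sets of $H^{\alpha/2}$. Under (A) we may assume that $p\geq2$. The Gagliardo-Nirenberg inequality and the conservation laws give
\[
X\leq C\big(1+X^{(p-2)/(2\alpha)}\big),
\]
where $C$ depends on $\|u_0\|_{H^{\alpha/2}}$. The exponent is less than $1$, so $X$ is bounded.

Under (B) we use $|F(z)|\lesssim z^2+|z|^{d+1}$ to get $X\lesssim\delta^2+X^{(d+1)/2}$. A continuity argument then gives $X\lesssim\delta^2$ if $\delta$ is small. In both cases the solution is global by Theorem \ref{MT3}.
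\end{proof}

\subsection{Existence}

\begin{proof}[Proof of Theorem \ref{MT2}]
Choose numbers $K_j\geq1$ with $K_{j+1}\geq4K_j$ and
\[
\sum_{|\xi|\geq K_j}|\xi|^{2s}|\hat u_0(\xi)|^2\leq2^{-j}.
\]
Let $\vartheta$ be smooth and nondecreasing, equal to $0$ on $(0,1]$ and to $1$ on $[2,\infty)$. Then
\[
a(\xi):=\xi^{2s}\Big(1+\sum_{j\geq1}\vartheta(\xi/K_j)\Big)
\]
is a weight, $\|u_0\|_a<\infty$, and $a(\xi)\xi^{-2s}\to\infty$ as $\xi\to\infty$.

Let $u^\nu$ be the smooth solution with initial datum $P_{[-\nu,\nu]}u_0$. By Lemma \ref{lem_coer}, these solutions are global and uniformly bounded in $H^{\alpha/2}$. By \eqref{weighted}, $\|u^\nu(t)\|_a$ is bounded uniformly in $\nu$ on bounded time intervals. Hence the high frequency tails of $u^\nu(t)$ are uniformly small in $H^s$. Since $f(u^\nu)$ is bounded in $L^\infty_tL^2_x$, each Fourier coefficient of $u^\nu$ is Lipschitz in time, uniformly in $\nu$.

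By the Arzel\`a-Ascoli theorem, a subsequence converges in $C([-T,T],H^s)$ for every $T$. The map $u\mapsto f(u)$ is continuous from $H^s$ to $L^2$, and the mass and the energy are continuous on $H^s$. The limit is therefore a solution of \eqref{gbo} with datum $u_0$. It conserves the mass and the energy, and it inherits \eqref{growth} from Theorem \ref{MT3}.
\end{proof}

\subsection{Uniqueness and continuity of the flow map}

\begin{proof}[Proof of Theorem \ref{MT1}]
Theorem \ref{MT2} provides a global solution satisfying \eqref{growth}. The assumption on $s$ implies $s>1/2$, so Theorem \ref{MTthm} applies and the solution is unique in $C(\R,H^s)$.

Fix $T>0$ and a bounded subset of $H^s$ consisting of data that satisfy (A) or (B). By \eqref{growth}, the corresponding solutions remain in a fixed ball of $H^s$ on $[-T,T]$. The flow on $[-T,T]$ is thus obtained by composing finitely many of the continuous local flows of Theorem \ref{MTthm}, and so it is continuous.
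\end{proof}

\end{document}
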